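\documentclass[aps,pra,nofootinbib,groupedaddress,twocolumn,final]{revtex4}
\usepackage{amsmath,amssymb}
\begin{document}

\def\bit{{\sf b}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cS{{\cal S}}
\def\tr{{\rm tr}\,}
\def\F{{\mathbb F}}
\def\sP{{\sf P}}
\def\sQ{{\sf Q}}
\newcommand\ket[1]{| #1 \rangle}
\newcommand\braket[2]{\langle #1|#2\rangle}
\newcommand\ketbra[2]{|#1\rangle\langle #2|}

\title{Arbitrarily long bit commitment secure against all quantum
attacks --- beating entanglement with causality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that a perfectly concealing bit commitment can be kept
binding for an arbitrarily long time against a committer with unlimited
entanglement, using two stations at a fixed distance. For the $m$-round
relativistic protocol of Lunghi {\em et al.} over a field of $q$
elements, the two opening probabilities obey
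$p_0+p_1\le 1+2m\sqrt{2/q}$ under every quantum attack. This bound was
known only for classical attacks, and for square $q$ it is optimal up to
a constant. The proof rests on a new inequality: with quantum side
information, a universal hash with $q$ values is easier to guess than
its input by at most $2/\sqrt q$. An explicit attack shows that Yuen's
protocol QBC4, which sought such security without spatial separation,
is not binding.
\end{abstract}
\maketitle

In Ref.~\cite{yuen}, Yuen proposed a quantum bit commitment protocol,
QBC4, and claimed that it is perfectly concealing and
$\epsilon$-binding. The committing party (Adam) was to be stopped by
his ignorance of a random choice made by the receiver (Babe). That
claim is false, and it cannot be repaired within the same model,
because the impossibility theorem \cite{mlc} also covers a receiver
with secret parameters \cite{dksw}. In this paper we obtain both
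properties in Kent's relativistic model \cite{kent}, where each party
has two stations and no signal travels faster than light. We use the
protocol of Lunghi {\em et al.} \cite{lunghi}, which holds a commitment
for $m$ rounds by exchanging elements of the finite field $\F_q$. Our
main result is that {\em for every $m$, every $q$, and every quantum
strategy of Adam, his probabilities $p_0$ and $p_1$ of opening $0$ and
$1$ satisfy}
\begin{equation}
p_0+p_1\le 1+2m\sqrt{2/q}.
\label{eq:main}
\end{equation}
No limit is placed on his entanglement, quantum memory, computing power
or number of agents. Chakraborty, Chailloux and Leverrier \cite{ccl}
proved (\ref{eq:main}), with the same constant, for a classical Adam,
and Fehr and Fillinger \cite{ff} independently proved a similar bound.
Both papers pose the quantum case as an open problem.

The idea is the following. At every moment, the message that opens the
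commitment depends on a random choice of Babe that has not yet reached
the agent who must send it. Each round replaces this message by a new
one. We show that the replacement raises Adam's optimum guessing
probability only by a small additive amount, even when his information
is quantum, and we add up these amounts.

Let us first see why secrecy alone does not work. In QBC4, Babe sends
two qubits $j\in\{\mu,\nu\}$, each entangled in a secret basis with a
qubit that she keeps. To each of them Adam applies the isometry
$\ket\psi\mapsto\frac12\sum_{i=1}^4\ket{e_i}V_i\ket\psi$, where the
$V_i$ are $I,\sigma_x,-i\sigma_y,\sigma_z$ and the $\ket{e_i}$ are an
orthonormal basis of his ancilla $\cH^A_j$. He returns the qubits,
exchanging them if $\bit=1$, and later opens by handing over the
ancillas. Let $\ket\Omega=(\ket{11}+\ket{22})/\sqrt2$, and regard
$\cH^A_j$ as two qubits $A'_jA''_j$ by setting
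$\ket{e_i}=(V_i^\dagger\otimes I)\ket\Omega$. Writing $\alpha_j$ for
the returned qubit, we have the teleportation identity
\begin{equation}
\frac12\sum_i\ket{e_i}_{A'_jA''_j}V_i\ket\psi_{\alpha_j}
=\ket\psi_{A'_j}\ket\Omega_{A''_j\alpha_j},
\label{eq:tele}
\end{equation}
as one checks by taking the inner product with each $\ket{e_i}$. By
linearity it holds whatever the input is entangled with. On
$\ket\Omega_{A''_\mu\alpha_\mu}\ket\Omega_{A''_\nu\alpha_\nu}$,
exchanging $\alpha_\mu$ with $\alpha_\nu$ has the same effect as
exchanging $A''_\mu$ with $A''_\nu$. The latter exchange is in Adam's
hands, does not depend on Babe's bases, and turns the honest state for
$0$ exactly into the honest state for $1$. Hence $p_0=p_1=1$ in QBC4,
for any number of pairs.

Now let Babe have two stations a distance $D$ apart, in units where the
speed of light is $1$. Let Adam have an agent next to each, and let his
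agents share a uniformly random $a\in\F_q$. At the first station Babe
releases a uniformly random challenge $x\in\F_q$, and Adam commits by
answering
\begin{equation}
y=a+x\bit .
\label{eq:one}
\end{equation}
He opens by announcing $\bit$ and $a$ at the second station before $x$
can get there. This is the two-prover commitment of
Refs.~\cite{bgkw,csst}. It is perfectly concealing, since $y$ is uniform
for either $\bit$.

Intuitively it is also binding, because the two possible openings
differ by $x$, which the second agent does not know. This has been
proved against entangled agents \cite{csst,lunghi}, with refinements
and extensions to strings in Refs.~\cite{cl,fillinger,weng}. However,
the commitment lasts for a time less than $D$. The relativistic
protocols with quantum messages \cite{kentq} are likewise limited by
the distance between the stations. Kent gave protocols of unlimited
duration, proved classical security, and conjectured quantum security
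\cite{kent}. The simpler protocol of Ref.~\cite{lunghi} postpones the
opening by committing to $a$ in the same manner, again and again. It
has been run for 24 hours \cite{verbanis}, with security resting on
the classical analysis. We know of no earlier proof, for any protocol,
that a commitment of arbitrary duration between stations at a fixed
distance withstands general quantum attacks.

The classical proof evaluates an agent's answers to two different
questions, and a quantum agent's first answer disturbs the state needed
for the second. Consecutive measurement theorems \cite{cl,weng} control
this disturbance in a single round, where the inputs are independent of
the shared state. From the second round on, the value being committed
is correlated with that state. The usual tools for quantum side
information \cite{tools} then lose a square root in the guessing
probability. That cannot be afforded even once when the probability has
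to stay near $\frac12$.

To see how this loss is avoided, let $\ell$ be a classical variable
with finitely many values, and let $R$ be a quantum system. Their joint
state is given by operators $\rho_\ell\ge0$ on $R$ whose sum $\rho$ has
unit trace. The optimum probability of guessing $\ell$ from $R$ is
\cite{ykl}
\begin{align}
g(\ell|R)&=\max_{\{M_\ell\}}\sum_\ell\tr M_\ell\rho_\ell\nonumber\\
&=\min\{\tr\sigma:\ \sigma\ge\rho_\ell\ \mbox{for all }\ell\},
\label{eq:dual}
\end{align}
where the maximum is over all measurements. Let $h$ be a random
function, independent of $\ell$ and $R$, with
$\Pr[h(\ell)=h(\ell')]\le\kappa$ for any two distinct values
$\ell,\ell'$. We claim that {\em for every $0<\delta\le1$,}
\begin{equation}
g\bigl(h(\ell)|h,R\bigr)\le(1-\delta)\,g(\ell|R)+\delta+\frac\kappa\delta .
\label{eq:hash}
\end{equation}
On the left, the measurement may depend on $h$. The choice
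$\delta=\sqrt\kappa$ shows that hashing gains at most $2\sqrt\kappa$.
We take all spaces to be finite-dimensional. No dimension appears in
(\ref{eq:hash}) and both sides are continuous in the trace norm, so it
extends to separable spaces by truncation.

The proof borrows a method from the theory of bound states: one counts
eigenvalues by the Birman--Schwinger principle and then integrates the
count, as Lieb and Thirring did \cite{bslt}. Related Gram matrix
estimates appear in Refs.~\cite{cl,leelami}. For Hermitian $H$, write
$H_+$ for its positive part and $n_+(H)$ for its number of strictly
positive eigenvalues. By Sylvester's law of inertia,
$n_+(THT^\dagger)=n_+(H)$ for invertible $T$.

We first prove a counting bound. {\em Let $J$ be a set of labels and
let $B$ be a positive definite operator such that $B-\rho_\ell$ is
positive definite for each $\ell\in J$. Put
$Y_\ell=(B-\rho_\ell)^{-1}\rho_\ell(B-\rho_\ell)^{-1}$. Then}
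\begin{equation}
n_+\Bigl(\sum_{\ell\in J}\rho_\ell-B\Bigr)\le
\sum_{\substack{\ell,\ell'\in J\\ \ell\ne\ell'}}\tr Y_\ell\rho_{\ell'} .
\label{eq:count}
\end{equation}
To show this, let $X_\ell=B^{-1/2}\rho_\ell B^{-1/2}$, so that
$0\le X_\ell<I$. The left side of (\ref{eq:count}) equals
$n_+(\sum_\ell X_\ell-I)$, and
\begin{equation}
\tr Y_\ell\rho_{\ell'}=\tr X_\ell(I-X_\ell)^{-2}X_{\ell'} .
\label{eq:YX}
\end{equation}
Take spectral decompositions
$X_\ell=\sum_{i\in N_\ell}\ketbra{v_i}{v_i}$ with disjoint index sets
$N_\ell$. Vectors in the same set are orthogonal, and
$\lambda_i=\braket{v_i}{v_i}<1$. The Gram matrix
$G_{ij}=\braket{v_i}{v_j}$ of all these vectors has the same nonzero
eigenvalues as $\sum_\ell X_\ell$. With
$\Lambda={\rm diag}(1-\lambda_i)$ we can write
$G-I=\Lambda^{1/2}(K-I)\Lambda^{1/2}$, where $K$ is Hermitian with zero
diagonal and
\begin{equation}
K_{ij}=\frac{\braket{v_i}{v_j}}{\sqrt{(1-\lambda_i)(1-\lambda_j)}},
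\qquad i\ne j .
\end{equation}
The left side of (\ref{eq:count}) is therefore the number of
eigenvalues of $K$ above $1$, which is at most
\begin{equation}
\tr K^2=\sum_{i\ne j}
\frac{|\braket{v_i}{v_j}|^2}{(1-\lambda_i)(1-\lambda_j)}
\le\sum_{i\ne j}\frac{|\braket{v_i}{v_j}|^2}{(1-\lambda_i)^2}.
\label{eq:K}
\end{equation}
Here we used $uu'\le(u^2+u'^2)/2$ and the symmetry between $i$ and $j$.
Terms with $i$ and $j$ in the same set $N_\ell$ vanish. The terms with
$i\in N_\ell$ and $j\in N_{\ell'}$, $\ell\ne\ell'$, add up to
(\ref{eq:YX}). This proves (\ref{eq:count}).

We can now prove (\ref{eq:hash}). Let $\sigma$ attain the minimum in
(\ref{eq:dual}), and set
\begin{equation}
B_0=(1-\delta)\sigma+\delta\rho,\qquad C_\ell=B_0-\rho_\ell .
\end{equation}
Then $\tr B_0=(1-\delta)g(\ell|R)+\delta$, and
\begin{equation}
C_\ell=(1-\delta)(\sigma-\rho_\ell)+\delta(\rho-\rho_\ell)
\ge\delta\sum_{\ell'\ne\ell}\rho_{\ell'}\ge0 .
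\label{eq:C}
\end{equation}
Fix $h$, and let $\rho^h_y$ be the sum of the $\rho_\ell$ with
$h(\ell)=y$. For any measurement $\{M_y\}$,
\begin{align}
\sum_y\tr M_y\rho^h_y&=\tr B_0+\sum_y\tr M_y(\rho^h_y-B_0)\nonumber\\
&\le\tr B_0+\sum_y\tr(\rho^h_y-B_0)_+ .
\label{eq:excess}
\end{align}
Every Hermitian $H$ satisfies $\tr H_+=\int_0^\infty n_+(H-tI)\,dt$.
For $t>0$, Eq.~(\ref{eq:C}) allows us to apply (\ref{eq:count}) with
$B=B_0+tI$ and $J=h^{-1}(y)$. The last sum in (\ref{eq:excess}) is thus
at most
\begin{equation}
\sum_{\substack{\ell\ne\ell'\\ h(\ell)=h(\ell')}}
\int_0^\infty\tr Y_\ell(t)\rho_{\ell'}\,dt ,
\label{eq:pairs}
\end{equation}
where $Y_\ell(t)=(C_\ell+tI)^{-1}\rho_\ell(C_\ell+tI)^{-1}\ge0$. Each
integral is nonnegative and does not depend on $h$, and each pair
occurs with probability at most $\kappa$. By (\ref{eq:C}), the average
of (\ref{eq:pairs}) over $h$ is then at most
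\begin{align}
&\frac\kappa\delta\sum_\ell\int_0^\infty\tr Y_\ell(t)C_\ell\,dt\nonumber\\
&\quad=\frac\kappa\delta\sum_\ell\tr\Bigl[\rho_\ell\int_0^\infty
C_\ell(C_\ell+tI)^{-2}dt\Bigr]\le\frac\kappa\delta ,
\end{align}
because the last integral is the projector onto the support of
$C_\ell$. Together with (\ref{eq:excess}), this proves (\ref{eq:hash}).

For one round of commitment, (\ref{eq:hash}) has the following
consequence. {\em Take any joint state of a classical $z\in\F_q$ and
two quantum systems $R$ and $E$. Let $x\in\F_q$ be uniform and
independent of all three. Let $y$ be obtained from $R$ by a measurement
that may depend on $x$, and $c$ from $E$ by a measurement that may
depend on $z$. Then, for $0<\delta\le1$,}
\begin{equation}
\Pr[y=c+xz]\le(1-\delta)\,g(z|R)+\delta+\frac1{\delta q}.
\label{eq:step}
\end{equation}
Indeed, the two measurements act on different systems, so we may
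measure $E$ first. This leaves a joint state of $\ell=(z,c)$ and $R$
that is independent of $x$. The event in (\ref{eq:step}) says that $y$
is a correct guess of $h_x(\ell)=c+xz$. Two different lines agree at no
more than one point, so (\ref{eq:hash}) applies with $\kappa=1/q$.
Finally $g(\ell|R)\le g(z|R)$, since a guess of $\ell$ contains a guess
of $z$ and measuring $E$ does not change the joint state of $z$ and
$R$.

The full protocol is obtained by extending (\ref{eq:one}) to a sequence
of $m$ rounds, with $m$ fixed in advance. Choose times $0<w<\tau$ with
$\tau+w<D$. Slot $k$ is the interval $[k\tau,k\tau+w]$, at the first
station for odd $k$ and at the second for even $k$. Call the spacetime
points at its beginning and end $\sP_k$ and $\sQ_k$. This timing ensures
that
\begin{equation}
\sP_k\not\preceq\sQ_j\quad\mbox{for $j<k$ and for $j=k+1$},
\label{eq:causal}
\end{equation}
where $\preceq$ means ``lies in the closed past light cone of.'' Babe
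releases an independent uniform $x_k\in\F_q$ at $\sP_k$ and must have
an answer $y_k$ by $\sQ_k$. The honest answer is $y_k=a_k+x_ka_{k-1}$,
where $a_0=\bit$ and $a_1,\ldots,a_m$ are independent, uniform, and
shared by Adam's agents. In slot $m+1$ he announces $\bit$ and $a_m$.
To verify an opening to the value $s$, Babe computes
\begin{equation}
z_0=s,\qquad z_k=y_k-x_kz_{k-1},
\label{eq:z}
\end{equation}
and accepts if the announced element equals $z_m$. An honest Adam has
$z_k=a_k$ and always passes.

A dishonest Adam may run any finite circuit of quantum operations, or
gates, on any initial state. The gates may sit anywhere in spacetime,
and the quantum wires between them need only respect $\preceq$. The
challenge $x_k$ enters through a gate at $\sP_k$, and the answer $y_k$
leaves through a measurement at $\sQ_k$. We may assume that he always
answers, since otherwise Babe rejects. Let $E_0$ consist of the input
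wires that feed gates in the past light cone of $\sQ_1$, and let $S_0$
consist of the other input wires. The value he tries to open is a
classical random variable $s\in\F_q$. It may be correlated in any way
with $E_0S_0$, and the challenges are independent of all three.

In the usual binding test, $s$ is a uniform bit that is independent of
$E_0$, while $S_0$ holds as many copies of it as Adam wishes. He thus
learns the desired bit everywhere outside the past light cone of his
first answer. We write $p_\bit$ for his success probability given
$s=\bit$, and call the protocol $\epsilon$-binding if always
$p_0+p_1\le1+\epsilon$. This includes the criterion of
Ref.~\cite{yuen}, that $p_1\le\epsilon$ when $p_0=1$.

Any such circuit can be arranged in rounds. Assign to each gate the
least $k\le m+1$ such that it lies in the past light cone of $\sQ_k$,
and call $k$ its index. Gates with no index cannot affect any message
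and may be removed. For $k\le m$, let $\cG^+_k$ be the gates of index
$k$ that lie in the closed future light cone of $\sP_k$, and let
$\cG^-_k$ be the other gates of index $k$. Let $\cG^-_{m+1}$ contain
all gates of index $m+1$. The index cannot decrease along a wire, and
no wire leads from $\cG^+_k$ to $\cG^-_k$. Hence the circuit can be
evaluated in the order
\begin{equation}
\cG^-_1,\ \cG^+_1,\ \ldots,\ \cG^-_m,\ \cG^+_m,\ \cG^-_{m+1}.
\end{equation}
By (\ref{eq:causal}), both the entry of $x_k$ and the exit of $y_k$
belong to $\cG^+_k$. Let $S_k$ be the wires that leave $\cG^+_k$, and
let $E_k$ be all of Adam's other wires at that stage. No wire of $S_k$
enters a gate of index $k+1$. For $k=0$ this is the definition of
$S_0$. For $k\ge1$ such a wire would give $\sP_k\preceq\sQ_{k+1}$,
contrary to (\ref{eq:causal}).

Round $k$ therefore has the following form. First $\cG^-_k$, which does
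not involve $x_k$, maps $E_{k-1}$ to two systems $R_kF_k$. Here $R_k$
consists of the wires that enter $\cG^+_k$, and $F_k$ is the rest. Then
$\cG^+_k$ acts on $R_k$, using $x_k$, and produces $y_k$ and $S_k$.
The wires $S_{k-1}$ are untouched, and
\begin{equation}
E_k=F_kS_{k-1}.
\end{equation}
The opening message is the outcome of a measurement on $E_m$ alone.

We now follow the induction of Ref.~\cite{ccl}, with (\ref{eq:step}) in
place of its classical lemma. Put $g_k=g(z_k|E_k)$, with $z_k$ as in
(\ref{eq:z}). Adam opens $s$ with probability at most $g_m$. Let $c$ be
the outcome of an optimum measurement on $E_k$ for guessing $z_k$. It
is correct exactly when $y_k=c+x_kz_{k-1}$. Just before $\cG^+_k$, the
joint state of $z_{k-1}$, $R_k$ and $E_k$ is independent of $x_k$, so
(\ref{eq:step}) applies. Also $g(z_{k-1}|R_k)\le g_{k-1}$, because
$R_k$ is obtained from $E_{k-1}$ by a channel. Hence
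\begin{equation}
1-g_k\ge(1-\delta)(1-g_{k-1})-\frac1{\delta q}.
\end{equation}
Iterating, and using $1-m\delta\le(1-\delta)^m\le1$, we find
\begin{equation}
g_m\le g_0+m\Bigl[\delta(1-g_0)+\frac1{\delta q}\Bigr].
\end{equation}
If $q(1-g_0)\ge1$, the choice $\delta=[q(1-g_0)]^{-1/2}$ gives
\begin{equation}
\Pr[\mbox{Adam opens }s]\le g_0+2m\sqrt{\frac{1-g_0}{q}},
\label{eq:general}
\end{equation}
where $g_0=g(s|E_0)$. If $q(1-g_0)<1$, the right side is at least $1$,
so (\ref{eq:general}) holds in every case. Thus Adam can open a value
hardly more often than he could have predicted it when he committed.
In the binding test $g_0=\frac12$ and the left side of
(\ref{eq:general}) is $(p_0+p_1)/2$. This proves (\ref{eq:main}).

With $q=2^n$, the protocol is therefore $\epsilon$-binding for $m$
rounds as soon as the message length satisfies
\begin{equation}
n\ge2\log_2(m/\epsilon)+3 .
\label{eq:n}
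\end{equation}
For example, $n=211$ suffices for $\epsilon=2^{-64}$ and $m=2^{40}$.
With stations $10$~km apart and $\tau=30\,\mu$s, that is more than a
year.

The order $m/\sqrt q$ cannot be improved for this protocol in general.
Suppose $D\le3\tau$, so that in slot $k$ Adam can know
$x_1,\ldots,x_{k-2}$. Bricout and Chailloux \cite{bc} then give a
classical attack which, in our way of counting rounds, achieves
\begin{equation}
p_0+p_1\ge2-\bigl[(1-1/q)(1-\omega_q)\bigr]^{\lfloor m/3\rfloor}.
\end{equation}
Here $\omega_q$ is the classical value of the game ${\rm CHSH}_q$,
which is the game of (\ref{eq:step}) with $z$ uniform and independent
of $RE$. It is $\Omega(q^{-1/2})$ when $q$ is an even power of a prime
\cite{bs}. For such $q$ and $3\le m\le\sqrt q$, the optimum value of
$p_0+p_1-1$ over quantum attacks is thus $\Theta(m/\sqrt q)$.
Entanglement improves on the best classical attack by at most a
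constant factor.

Two further questions from the earlier work are answered along the way.
The first concerns strings. Fix Adam's behavior in the past light cone
of $\sQ_1$, let $p_s$ be his optimum probability of then opening
$s\in\F_q$, and put $\eta=2m/\sqrt q$. Taking $s$ uniform on a set
$\cS$ in (\ref{eq:general}) gives $\sum_{s\in\cS}(p_s-\eta)\le1$. The
choice $\cS=\{s:p_s>\eta\}$ shows that there is a probability
distribution $\pi$ with
\begin{equation}
p_s\le\pi_s+\eta\qquad\mbox{for all }s\in\F_q .
\end{equation}
By a maximal coupling of $\pi$ with the opened value, this is the
``fairly weak'' binding property of Ref.~\cite{ff}, now against quantum
attacks and for any number of rounds.

The second concerns the entangled value $\omega^*$ of ${\rm CHSH}_q$
when the input $z$ has an arbitrary distribution with largest
probability $p$. Bounds on it were asked for in Refs.~\cite{ccl,ppp}.
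Here $g(z|R)=p$, and optimizing $\delta$ in (\ref{eq:step}) as above
yields
\begin{equation}
\omega^*\le p+2\sqrt{(1-p)/q}.
\label{eq:chsh}
\end{equation}
For $z$ uniform on a subfield of $1/p$ elements, the tight consecutive
measurement theorem gives $\omega^*(\omega^*-p)^2\le(1-p)^2/q$
\cite{weng}. That is sharper than (\ref{eq:chsh}) by a constant factor
for a few inputs, including a single round with a bit. It allows,
however, an excess $\omega^*-p$ of order
$\min\{(pq)^{-1/2},q^{-1/3}\}$, whereas in (\ref{eq:chsh}) the excess
is at most $2q^{-1/2}$ for every $p$.

It remains to consider a dishonest Babe, who may keep a quantum memory
and choose her challenges adaptively. Adam's agents read each challenge
as a classical element of $\F_q$ and answer it once, within its slot.
The slots do not overlap in time. When $x_k$ is read, $a_k$ has not yet
been used, so it is independent of $\bit$, $a_{k-1}$, $x_k$ and all of
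Babe's systems. The answer $y_k$ is then uniform and independent of all
of these. By induction on $k$, her state before the opening is the one
she would get from independent uniform answers, and so
$\rho^B_0=\rho^B_1$. The protocol, with the parameters for which we
have proved it secure, is summarized below.

\begin{center}
\vskip 0.12in
\framebox{
\begin{minipage}{0.9\columnwidth}
\vskip 0.1in
\underline{PROTOCOL of Ref.~\cite{lunghi}}

{\small \begin{enumerate}
\item[(i)] The parties fix $m$, $\epsilon$, and $q=2^n$ obeying
(\ref{eq:n}). Adam's agents share independent uniform
$a_1,\ldots,a_m\in\F_q$, and $a_0=\bit$.
\item[(ii)] In slots $k=1,\ldots,m$, which alternate between the
stations and obey (\ref{eq:causal}), Babe sends a fresh uniform $x_k$
and Adam returns $y_k=a_k+x_ka_{k-1}$. The first slot commits $\bit$
and the others sustain the commitment.
\item[(iii)] In slot $m+1$ Adam announces $\bit$ and $a_m$. Babe
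collects her records. She accepts if every message was on time and the
announced element equals $z_m$ of (\ref{eq:z}) with $s=\bit$.
\end{enumerate}
\vskip 0.1in
}
\end{minipage}
}
\end{center}
\vskip 0.15in

This protocol is perfectly concealing and $\epsilon$-binding against
all quantum attacks, although the honest parties need only classical
devices. It lies outside the impossibility theorem because the cheating
transformation of that theorem acts on all of Adam's systems, and here
$S_m$ cannot reach the opening in time. The guarantee is the stand-alone
one stated in (\ref{eq:general}), and we make no claim of security
under arbitrary composition. Nor do we settle Kent's conjecture for his
own protocols \cite{kent}, which link their rounds in a different way.

\end{document}
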